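\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,url}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\NN{{\mathbb N}}
\def\A{{\mathcal A}}
\def\M{{\mathcal M}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\G{{\mathcal G}}
\def\Q{{\mathcal Q}}
\def\cS{{\mathcal S}}
\def\T{{\mathcal T}}
\def\<{\langle}
\def\>{\rangle}
\def\dom{{\mathrm{Dom}}}
\def\supp{{\mathrm{supp}\,}}
\def\im{{\mathrm{Im}\,}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Energy bounds and strong locality of Wightman fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wightman fields commute at spacelike distance on a dense domain. It is an old question whether they are strongly local, that is, whether the von Neumann algebras they generate commute as well. We prove that polynomial energy bounds of any degree imply strong locality, in every spacetime dimension and on the circle. No conformal symmetry is needed, and it is enough that the fields be bounded by $e^{a\sqrt H}$ for each $a>0$. This follows from a commutator theorem for pairs of operators, in which the square root is optimal. We then prove that the Wightman axioms alone do not imply strong locality. In two dimensions we construct hermitian scalar fields with a unique vacuum which are not associated with any local net, even on a larger Hilbert space. In fact this behaviour is generic.
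\end{abstract}

\section{Introduction}

The two classical axiomatizations of quantum field theory express Einstein causality in different ways. In the Wightman axioms \cite{SW}, fields smeared in spacelike separated regions are unbounded operators which commute on a common dense domain. In the Haag--Kastler axioms \cite{Haag}, such regions carry commuting algebras of bounded operators. To pass from the first setting to the second, one takes the von Neumann algebras generated by the closures of the smeared fields. The fields are called \emph{strongly local} if these algebras commute at spacelike distance. Since Nelson's example \cite[Section 10]{Nelson} it has been known that commutativity on a domain does not imply such a conclusion for general operators. Whether it does for Wightman fields has been asked since the 1960s; see \cite{BY92} for a review.

Borchers and Zimmermann \cite{BZ} gave a positive answer when the vacuum is an analytic vector for the fields. Driessler and Fr\"ohlich \cite{DF} did so for fields with \emph{linear} energy bounds, which is the case $s=1$ of
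\begin{equation}\label{eq:poly}
 \|\phi(f)\Psi\|\le C_f\|(1+H)^s\Psi\|,
\end{equation}
where $H$ is the Hamiltonian. Both conditions already fail for high Wick powers of a free field. The natural hypothesis is a \emph{polynomial} energy bound, namely \eqref{eq:poly} with arbitrary $s$. For instance, it holds for the fields which Fredenhagen and Hertel \cite{FH} extract from a Haag--Kastler net. Driessler, Summers and Wichmann \cite{DSW} and Borchers and Yngvason \cite{BY90} studied such fields, and more generally fields bounded by $e^{H^\alpha}$ with $\alpha<1$. They showed that strong locality is then equivalent to a further condition: the existence of one ``intrinsically local'' operator, or an additional positivity property of the Wightman functions. See also \cite{Buchholz}. These works left open whether the further conditions are really restrictions.

Recent progress concerns chiral conformal field theory, where strong locality is the link between unitary vertex operator algebras (VOAs) and conformal nets \cite{CKLW}. Carpi, Tanimoto and Weiner \cite{CTW} went beyond linear bounds. They proved strong locality for primary fields of conformal dimension $d$ which obey \eqref{eq:poly} with the smallest possible exponent $s=d-1$. In \cite{OpenAI} this exponent was established for strongly rational unitary VOAs, which are therefore strongly local. Henriques and Tener \cite{HT} characterized strong locality of a unitary VOA by the boundedness of operators attached to annuli. All these proofs rely on the Virasoro algebra.

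Our first result removes the restrictions on the exponent, the symmetry and the dimension: \emph{every family of Wightman fields with polynomial energy bounds is strongly local} (Theorem \ref{th:wightman} and Corollary \ref{cr:circle}). It follows from a statement about two operators $A,B$ and a positive Hamiltonian (Theorem \ref{th:main}). Suppose that $A$ and $B$ are symmetric and bounded by $e^{a\sqrt H}$, and that in the weak sense
\begin{equation}\label{eq:intro}
 [e^{itH}Ae^{-itH},B]=0\qquad\text{for }|t|<\delta .
\end{equation}
If $\delta>5a^2$, then the closures of $A$ and $B$ strongly commute. Essential self-adjointness is not assumed. The statement becomes false if $5$ is replaced by a sufficiently small constant (Proposition \ref{pr:sharp}).

The usual commutator theorems use \eqref{eq:intro} only at $t=0$. We use the whole interval, as follows. We average $A^2$ in time with the weight $1/\cosh\mu t$. This weight changes little under complex translations of size $1/(4\mu)$, and so the resolvent of the averaged operator preserves exponential decay in energy. It then becomes legitimate to compute the commutator of this resolvent with $B$. Only the tail $|t|\ge\delta$ of the weight contributes. The tail has size $e^{-\mu\delta}$, whereas the unboundedness of $A$ and $B$ costs a factor $e^{5a^2\mu}$, and we let $\mu\to\infty$.

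Our second result is that some hypothesis beyond the axioms is needed: \emph{in two spacetime dimensions there is a hermitian scalar field which satisfies all Wightman axioms, including uniqueness of the vacuum, and is not strongly local} (Theorem \ref{th:counter}). It cannot be associated with a local net even after enlarging the Hilbert space. Moreover, the fields which can be so associated are nowhere dense. To our knowledge no counterexample with a unique vacuum was known.

The obstruction comes from positive functionals on $\CC[t_1,t_2]$ which are not given by measures. If degenerate vacua are allowed, one can regard $t_1,t_2$ as constant fields, and this source of pathologies is well known, cf.\ \cite{BY75}. The difficulty is to make the vacuum unique. We achieve this by taking a Poisson gas of massless free bosons, each with its zero mode distributed by Lebesgue measure, and attaching a copy of $t_1,t_2$ to each member of the gas.

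Section \ref{sec:prel} fixes the terminology. Section \ref{sec:main} contains the commutator theorem, its applications to fields and the proof of its optimality. The counterexample is constructed in Section \ref{sec:counter}, which can be read independently of Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prel}

\subsection{Strong commutativity}

Scalar products are linear in the second argument. For a closed densely defined operator $A$, let $W^*(A)$ be the smallest von Neumann algebra with which $A$ is affiliated. A bounded self-adjoint $X$ lies in $W^*(A)'$ if and only if $XA\subset AX$. Two closed operators \textbf{strongly commute} if the algebras they generate commute. We write
\[
 R(A)=(1+A^*A)^{-1}.
\]

\begin{lemma}\label{lm:generate}
The operators $R(A+\lambda)$, $\lambda\in\CC$, generate $W^*(A)$.
\end{lemma}
\begin{proof}
They belong to $W^*(A)$. A unitary $V$ commuting with all of them commutes with each $|A+\lambda|$. Hence it preserves $\dom(A)$, and $\|(A+\lambda)V\xi\|=\|(A+\lambda)\xi\|$ there. Comparing $\lambda=0,1,i$ gives $\<V\xi,AV\xi\>=\<\xi,A\xi\>$. By polarization $V^*AV=A$, so $V\in W^*(A)'$.
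\end{proof}

\subsection{Energy bounds}

Let $H\ge0$ be self-adjoint on a Hilbert space $\cH$ and let $U(t)=e^{itH}$. Put
\[
 \|\xi\|_a=\|e^{a\sqrt H}\xi\|,\qquad \D=\bigcap_{a\ge0}\dom(e^{a\sqrt H}).
\]
These norms make $\D$ a Fr\'echet space, on which $U$ acts isometrically and strongly continuously. The space $\E$ of vectors with bounded spectral support for $H$ is dense in $\D$. Since $a\sqrt E\le a^2\mu+E/(4\mu)$ for $\mu>0$, we have $\dom(e^{H/(4\mu)})\subset\D$ and
\begin{equation}\label{eq:compare}
 \|\xi\|_a\le e^{a^2\mu}\,\|e^{H/(4\mu)}\xi\|.
\end{equation}

Consider operators $A:\D\to\cH$ having a formal adjoint $A^\dagger:\D\to\cH$, so that $\<A^\dagger\eta,\xi\>=\<\eta,A\xi\>$. They are closable. We say that $A$ is of \textbf{type} $a\ge0$ if
\[
 \|A\xi\|+\|A^\dagger\xi\|\le C\|\xi\|_a\qquad(\xi\in\D).
\]
We say that it is \textbf{regular of type} $a$ if for every $b\ge0$
\[
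 \|A\xi\|_b+\|A^\dagger\xi\|_b\le C_b\|\xi\|_{a+b}\qquad(\xi\in\D).
\]
Regular operators map $\D$ continuously into itself. We write $A(t)=U(t)AU(-t)$.

Two operators $A,B$ as above \textbf{weakly commute} if $\<A^\dagger\eta,B\xi\>=\<B^\dagger\eta,A\xi\>$ for all $\xi,\eta\in\D$. For regular operators this means $AB=BA$ on $\D$. We call $A$ and $B$ \textbf{$\delta$-separated} if both $A(t)$ and $A^\dagger(t)$ weakly commute with $B$ for all $|t|<\delta$.

\subsection{Wightman fields and strong locality}

Let $\{\phi^{(j)}\}$ be the hermitian components of a family of Bose fields on $n$-dimensional Minkowski space, $n\ge2$, satisfying the Wightman axioms \cite[Section 3-1]{SW}. In particular, the vacuum $\Omega$ is cyclic and spans the translation invariant vectors. Let $H$ be the generator of time translations. Let $\D_W$ be the span of $\Omega$ and the vectors
\begin{equation}\label{eq:domain}
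 \int F(x_1,\dots,x_k)\,\phi^{(j_1)}(x_1)\cdots\phi^{(j_k)}(x_k)\Omega\,dx,\qquad F\in\cS(\RR^{nk}).
\end{equation}
These vectors depend continuously on $F$, so a smeared field has the same closure on $\D_W$ as on the polynomial domain. For an open set $O$, let $\A(O)$ be the von Neumann algebra generated by the closures of all $\phi^{(j)}(f)$ with $f\in C_c^\infty(O)$. The family is \textbf{strongly local} if $\A(O_1)$ and $\A(O_2)$ commute whenever $O_1$ and $O_2$ are spacelike separated.

Our hypothesis will be the following.
\begin{enumerate}
\item[(E)] For all $j$, all $f\in C_c^\infty(\RR^n)$ and all $a>0$ there is $C$ such that $\|\phi^{(j)}(f)\Psi\|\le C\|\Psi\|_a$ for $\Psi\in\D_W\cap\E$.
\end{enumerate}
It follows from \eqref{eq:poly}, even if $s$ depends on $j$ and $f$. It also follows from bounds by $e^{H^\alpha}$ with $\alpha<\frac12$.

\section{Energy bounds and strong locality}\label{sec:main}

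\subsection{Smoothing in time}

We first reduce the problem to regular operators. Smoothing in time, as a way of turning weak commutation with a bounded operator into strong commutation, is taken from \cite{DSW}; see also \cite[Lemma 6.5]{CKLW}.

For $\epsilon>0$, let $\G_\epsilon$ be the set of real $h\in C_c^\infty(-\epsilon,\epsilon)$ such that $\sup|h^{(k)}|\le C^{k+1}k!^{3/2}$ for some $C$ and all $k$. This Gevrey class contains a positive approximate identity at every point of $(-\epsilon,\epsilon)$. For $h\in\G_\epsilon$ we set $A_h\xi=\int h(t)A(t)\xi\,dt$.

\begin{lemma}\label{lm:smooth}
If $A$ is of type $a$ and $h\in\G_\epsilon$, then $A_h$ is regular of type $a$.
\end{lemma}
\begin{proof}
As $(A_h)^\dagger=(A^\dagger)_h$, it suffices to estimate $A_h$. The operator $X=Ae^{-a\sqrt H}$ is bounded and $A_h=X_he^{a\sqrt H}$. Let $P_m$ be the spectral projection of $H$ for $[m,m+1)$. Then
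\[
 P_mX_hP_n=\int e^{it(m-n)}h(t)F(t)\,dt,\qquad F(t)=e^{it(H-m)}P_mXP_ne^{-it(H-n)},
\]
and $\|F^{(k)}(t)\|\le2^k\|X\|$. Integrating by parts $k$ times gives
\[
 |m-n|^k\,\|P_mX_hP_n\|\le C_1^{k+1}k!^{3/2},
\]
with $C_1$ independent of $k,m,n$. Take for $k$ the integer part of $(|m-n|/(eC_1))^{2/3}$. We obtain $\|P_mX_hP_n\|\le C_2e^{-c|m-n|^{2/3}}$ with $c>0$. Hence
\[
 \|e^{b\sqrt H}P_mX_hP_ne^{-b\sqrt H}\|\le C_2\,e^{b\sqrt{|m-n|+1}-c|m-n|^{2/3}}.
\]
The right side is summable in $m-n$. So $e^{b\sqrt H}X_he^{-b\sqrt H}$ is everywhere defined and bounded for each $b\ge0$, which is the claim.
\end{proof}

\begin{lemma}\label{lm:weakstrong}
Let $A$ be of type $a$, let $X$ be bounded and self-adjoint, and let $\epsilon>0$. If
\[
 \<A_h^\dagger\eta,X\xi\>=\<X\eta,A_h\xi\>\qquad\text{for all }\xi,\eta\in\E,\ h\in\G_\epsilon,
\]
then $X\in W^*(\overline A)'$.
\end{lemma}
\begin{proof}
By continuity the identity holds for $\xi,\eta\in\D$, and with $A(s)$ in place of $A_h$ for $|s|<\epsilon$. Conjugating by $U(s)$ we get $\<A^\dagger\eta,X(t)\xi\>=\<\eta,X(t)A\xi\>$ for $|t|<\epsilon$. We integrate this against $h\in\G_\epsilon$. Since $X|_\D$ is of type $0$, Lemma \ref{lm:smooth} gives $X_h\xi\in\D$, and so $AX_h\xi=X_hA\xi$. When $h$ runs through an approximate identity at $0$, we have $X_h\to X$ strongly. Thus $X\xi\in\dom(\overline A)$ and $\overline AX\xi=XA\xi$ for $\xi\in\D$, which implies $X\overline A\subset\overline AX$.
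\end{proof}

\subsection{An averaged resolvent}

Let $A$ be regular of type $a$. The resolvent $R(\overline A)$ need not map $\E$ into the domain of another operator such as $B$. We approximate it by operators which do. For $\mu>0$ put
\[
 w_\mu(t)=\frac{\mu}{\pi\cosh\mu t},\qquad Q_\mu\xi=\int_\RR w_\mu(t)A^\dagger(t)A(t)\xi\,dt\qquad(\xi\in\D).
\]
The function $w_\mu$ is a probability density, and the integral converges in $\D$. Thus $Q_\mu$ is a positive symmetric operator mapping $\D$ into itself. Let $R_\mu$ be the inverse of the Friedrichs extension of $1+Q_\mu$. The next proof uses holomorphic families of forms in the manner of \cite[Section VII.4]{Kato}.

\begin{proposition}\label{pr:analytic}
For $\xi\in\E$ we have $R_\mu\xi\in\dom(e^{H/(4\mu)})$ and
\[
 \|e^{H/(4\mu)}R_\mu\xi\|\le2\|e^{H/(4\mu)}\xi\|.
\]
In particular $R_\mu\xi\in\D$ and $(1+Q_\mu)R_\mu\xi=\xi$.
\end{proposition}
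\begin{proof}
Let $\Q\subset\cH$ be the completion of $\D$ for the scalar product
\[
 (\eta,\xi)=\<\eta,\xi\>+\int w_\mu(t)\<A(t)\eta,A(t)\xi\>\,dt.
\]
The inclusion $\iota:\Q\to\cH$ is a contraction, and $R_\mu=\iota\iota^*$.

For real $t$ and complex $z$ with $|z|<\log\frac43$,
\[
 \left|\frac{\cosh(t-z)}{\cosh t}-1\right|=|\cosh z-1-\tanh t\,\sinh z|\le e^{|z|}-1<\frac13 .
\]
Hence $|w_\mu(t-z)-w_\mu(t)|\le\frac12w_\mu(t)$ for $z$ in the disc $\mu|z|<\log\frac43$. For such $z$, the formula
\[
 (\eta,K(z)\xi)=\int\big(w_\mu(t-z)-w_\mu(t)\big)\<A(t)\eta,A(t)\xi\>\,dt\qquad(\xi,\eta\in\D)
\]
defines an operator $K(z)$ on $\Q$ of norm at most $\frac12$, which depends holomorphically on $z$. Therefore
\[
 S(z)=\iota\,(1+K(z))^{-1}\iota^*
\]
is holomorphic in the disc, and $\|S(z)\|\le2$.

For real $s$ in the disc, a change of variable gives
\[
 (\eta,(1+K(s))\xi)=(U(-s)\eta,U(-s)\xi).
\]
So $U(-s)$ acts boundedly on $\Q$, and the identity extends to $\Q$. For $\xi\in\cH$, the vector $u=S(s)\xi$ then satisfies
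\[
 (U(-s)\eta,U(-s)u)=\<\eta,\xi\>=\<U(-s)\eta,U(-s)\xi\>\qquad(\eta\in\D).
\]
This says that $U(-s)u=R_\mu U(-s)\xi$, that is, $S(s)=U(s)R_\mu U(-s)$. By analytic continuation,
\[
 \<\eta,S(z)\xi\>=\<e^{-i\bar zH}\eta,R_\mu e^{-izH}\xi\>\qquad(\xi,\eta\in\E)
\]
throughout the disc. Put $\beta=1/(4\mu)$. Since $\frac14<\log\frac43$, we may take $z=-i\beta$. Replacing $\xi$ by $e^{\beta H}\xi$, we find
\[
 |\<e^{\beta H}\eta,R_\mu\xi\>|\le2\|\eta\|\,\|e^{\beta H}\xi\|.
\]
The claim follows because $\E$ is a core for $e^{\beta H}$.
\end{proof}

\begin{proposition}\label{pr:limit}
As $\mu\to\infty$, $R_\mu$ converges weakly to $R(\overline A)$.
\end{proposition}
\begin{proof}
The $R_\mu$ are contractions. It is thus enough to fix $\xi\in\E$, to suppose that $u_\mu=R_\mu\xi$ converges weakly to some $u$ along a sequence $\mu\to\infty$, and to show that $u=R(\overline A)\xi$.

The operators $M_\mu=\int w_\mu(t)U(-t)\,dt$ are self-adjoint, preserve $\D$ and tend strongly to $1$. Hence $M_\mu u_\mu\to u$ weakly. By convexity,
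\[
 \|AM_\mu u_\mu\|^2\le\int w_\mu(t)\|AU(-t)u_\mu\|^2dt=\<u_\mu,Q_\mu u_\mu\>\le\<u_\mu,\xi\>\le\|\xi\|^2 .
\]
The graph of $\overline A$ is weakly closed, so $u\in\dom(\overline A)$. For $\eta\in\D$ we have $Q_\mu\eta\to A^\dagger A\eta$ in norm, and therefore
\[
 \<\eta,\xi\>=\lim\<(1+Q_\mu)\eta,u_\mu\>=\<\eta,u\>+\<A\eta,\overline Au\>.
\]
As $\D$ is a core for $\overline A$, this means $(1+A^*\overline A)u=\xi$.
\end{proof}

\subsection{Strong locality through energy bounds}

\begin{theorem}\label{th:main}
Let $A$ and $B$ be of type $a$ and $\delta$-separated, where $\delta>5a^2$. Then $\overline A$ and $\overline B$ strongly commute.
\end{theorem}
\begin{proof}
Assume first that $A$ and $B$ are regular. We claim that
\begin{equation}\label{eq:claim}
 \<B^\dagger\eta,R(\overline A)\xi\>=\<R(\overline A)\eta,B\xi\>\qquad(\xi,\eta\in\E).
\end{equation}
Let $\mu\ge1$, $u=R_\mu\xi$ and $v=R_\mu\eta$. By Proposition \ref{pr:analytic} these vectors lie in $\D$, and $\xi=(1+Q_\mu)u$, $\eta=(1+Q_\mu)v$. Since $A^\dagger(t)A(t)$ commutes with $B$ on $\D$ for $|t|<\delta$, we get
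\[
 \<B^\dagger\eta,R_\mu\xi\>-\<R_\mu\eta,B\xi\>=\<v,[Q_\mu,B]u\>=\int_{|t|\ge\delta}w_\mu(t)\<v,[A^\dagger(t)A(t),B]u\>\,dt .
\]
The scalar product under the integral has modulus at most
\[
 \|A(t)v\|\,\|A(t)Bu\|+\|B^\dagger v\|\,\|A^\dagger(t)A(t)u\|\le C\|v\|_a\|u\|_{2a},
\]
where $C$ depends only on $A$ and $B$. By \eqref{eq:compare} and Proposition \ref{pr:analytic},
\[
 \|v\|_a\le2e^{a^2\mu}\|e^{H/4}\eta\|,\qquad\|u\|_{2a}\le2e^{4a^2\mu}\|e^{H/4}\xi\|.
\]
Moreover $\int_{|t|\ge\delta}w_\mu\le2e^{-\mu\delta}$. The integral is therefore $O(e^{-\mu(\delta-5a^2)})$, and \eqref{eq:claim} follows from Proposition \ref{pr:limit}.

In the general case, choose $\epsilon>0$ with $\delta-2\epsilon>5a^2$. For $h,k\in\G_\epsilon$ and $\lambda\in\CC$, the operators $A_h+\lambda$ and $B_k$ are $(\delta-2\epsilon)$-separated. They are regular of type $a$ by Lemma \ref{lm:smooth}, so they satisfy \eqref{eq:claim}. As $k$ is arbitrary, Lemma \ref{lm:weakstrong} shows that $R(\overline{A_h}+\lambda)\in W^*(\overline B)'$. By Lemma \ref{lm:generate}, $W^*(\overline{A_h})$ commutes with $W^*(\overline B)$ for every $h\in\G_\epsilon$. Thus each self-adjoint $X\in W^*(\overline B)$ satisfies the hypothesis of Lemma \ref{lm:weakstrong} for $A$, and so belongs to $W^*(\overline A)'$.
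\end{proof}

\begin{theorem}\label{th:wightman}
In any spacetime dimension, a family of Wightman fields satisfying {\rm(E)} is strongly local. In particular this holds for fields with polynomial energy bounds. The algebras $\A(O)$ then form a local Poincar\'e covariant net with positive energy and cyclic vacuum $\Omega$.
\end{theorem}
\begin{proof}
Let $\theta\in C_c^\infty(\RR)$ be equal to $1$ near $0$. The operator $\theta(H/r)$ acts on the vector \eqref{eq:domain} by multiplying the Fourier transform of $F$ by $\theta((p_1^0+\dots+p_k^0)/r)$. Hence it maps $\D_W$ into $\D_W\cap\E$. As $r\to\infty$ the new test function tends to $F$ in $\cS$, so $\D_W\cap\E$ is a core for every smeared field. This space is also dense in $\D$. Indeed, $\theta(H/r)$ is continuous from $\cH$ to $\D$, and it fixes any given vector of $\E$ when $r$ is large.

By (E), the restriction of $\phi^{(j)}(f)$ to $\D_W\cap\E$ extends by continuity to an operator on $\D$. The extension has the same closure as $\phi^{(j)}(f)$, and its formal adjoint is the extension of $\phi^{(j)}(\bar f)$. It is of type $a$ for every $a>0$.

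Let $f$ and $g$ have compact, spacelike separated supports. They remain so when $f$ is translated in time by less than some $\delta>0$. By locality and continuity, the extensions of $\phi^{(j)}(f)$ and $\phi^{(k)}(g)$ are $\delta$-separated. Theorem \ref{th:main} with $5a^2<\delta$ now gives strong locality.

Isotony, covariance and positivity of the energy are clear. The projection onto the closure of $(\bigvee_O\A(O))\Omega$ fixes $\Omega$ and commutes with the closures of all fields smeared with compactly supported functions. It therefore fixes a dense set of vectors, so $\Omega$ is cyclic.
\end{proof}

\paragraph{Fields on the circle.}
Let $V$ be an inner product space which is the algebraic direct sum of the eigenspaces of a symmetric operator $L_0\ge0$. Consider hermitian fields on $V$ whose modes satisfy $[L_0,\phi_m]=-m\phi_m$ and the polynomial energy bounds
\[
 \|\phi_m\Psi\|\le C(1+|m|)^r\|(1+L_0)^s\Psi\|.
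\]
The smeared fields $\phi(f)=\sum_m\hat f_m\phi_m$, $f\in C^\infty(S^1)$, extend to $C^\infty(L_0)$ and preserve it. They satisfy \eqref{eq:poly} with $H=L_0$, and $e^{itL_0}$ acts on them by rotating $f$. A family of such fields is local if fields smeared with disjoint supports commute on $C^\infty(L_0)$. This is equivalent to locality of the formal series \cite[Appendix A]{CKLW}. The family is strongly local if the closures of these operators strongly commute.

\begin{corollary}\label{cr:circle}
Every local family of hermitian fields on the circle with polynomial energy bounds is strongly local.
\end{corollary}
\begin{proof}
We have $V\subset\D\subset C^\infty(L_0)$, so $\D$ is a core for the smeared fields. They are of type $a$ for all $a>0$. Disjoint supports remain disjoint under small rotations, and Theorem \ref{th:main} applies.
\end{proof}

Thus the optimal exponent, the primary fields and the Virasoro algebra can all be dispensed with in the criterion of \cite[Theorem 3.7]{CTW}.

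\begin{remark}
Fermi fields are covered as well. Let $\Gamma$ be the unitary which defines the even and odd subspaces, and put $Z=(1+i\Gamma)/(1+i)$. It commutes with $H$. Homogeneous operators $A,B$ commute in the graded sense exactly when $A$ commutes with $ZBZ^*$. The proof of Theorem \ref{th:wightman} then gives twisted locality, $Z\A(O_2)Z^*\subset\A(O_1)'$. Note also that Theorem \ref{th:main} involves neither a vacuum nor any symmetry other than time translation.
\end{remark}

\subsection{Optimality of the square root}

The exponentials of two operators with commutator $2\pi i$ commute algebraically but not strongly, an observation which goes back to Fuglede \cite{Fuglede}. We arrange that this persists for an interval of times.

\begin{proposition}\label{pr:sharp}
There are $H\ge0$, numbers $a,\delta>0$ and $\delta$-separated symmetric operators $A,B$ of type $a$ whose closures do not strongly commute.
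\end{proposition}
\begin{proof}
Let $J$ be the $\mathrm U(1)$-current on its vacuum Fock space, with $[J_m,J_n]=m\delta_{m+n,0}$, and let $H=L_0$. Then $[J(f),J(g)]=\frac i{2\pi}\int_0^{2\pi}fg'$. Take disjoint closed arcs $I_+$ and $I_-$. Choose a smooth real $g$ which increases by $2\pi$ on $I_+$, decreases by $2\pi$ on $I_-$ and is locally constant elsewhere. Choose a smooth real $f$ equal to $2\pi$ near $I_+$ and to $0$ near $I_-$. For some $\delta>0$,
\[
 [J(f)(t),J(g)]=2\pi i\qquad(|t|<\delta).
\]

A vector $\xi$ of energy $k$ has at most $k$ particles, so $\|J(f)^n\xi\|\le C^n(k+n)^{n/2}\|\xi\|$. Using $(k+n)^{n/2}\le2^n(k^{n/2}+n^{n/2})$, we get for each $r>0$
\[
 \sum_n\frac{r^n}{n!}\|J(f)^n\xi\|\le C_r\,e^{2rC\sqrt k}\|\xi\|.
\]
The same holds for $g$. Summing over $k$, we see that $\D$ consists of entire vectors for $J(f)(t)$ and $J(g)$. We also see that $A=e^{J(f)}|_\D$ and $B=e^{J(g)}|_\D$ are of type $a$ for $a>2C$. Matrix elements of the Weyl relation
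\[
 e^{ixJ(f)(t)}e^{iyJ(g)}=e^{-2\pi ixy}\,e^{iyJ(g)}e^{ixJ(f)(t)}
\]
between vectors of $\D$ can therefore be continued to $x=y=-i$. This shows that $A$ and $B$ are $\delta$-separated. In the same way,
\[
 \<A\Omega,B\Omega\>=e^{i\pi}\<\Omega,e^{J(f+g)}\Omega\><0 .
\]
The Friedrichs extensions of the positive operators $A$ and $B$ are affiliated with $W^*(\overline A)$ and $W^*(\overline B)$. If these algebras commuted, the joint spectral theorem would give $\<A\Omega,B\Omega\>\ge0$.
\end{proof}

The ratio $\delta/a^2$ is unchanged when $H$ is rescaled. Hence the hypothesis of Theorem \ref{th:main} is optimal up to the value of the constant $5$.

\section{Wightman fields without a local net}\label{sec:counter}

From now on spacetime is $\RR^{1+1}$, and we consider a single hermitian scalar field.

\subsection{An inequality for moments}

We use a very weak notion of association. A Wightman field $\phi$ on $\cH$ is \textbf{associated with a local net} if there are a Hilbert space $\hat\cH\supset\cH$ and von Neumann algebras $\M(O)$ on $\hat\cH$, indexed by double cones and commuting at spacelike separation, such that
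\begin{equation}\label{eq:assoc}
 \<\phi(f)\eta,X\xi\>=\<\eta,X\phi(f)\xi\>
\end{equation}
for all real $f\in C_c^\infty(O)$, $X\in\M(O)'$ and $\xi,\eta\in\D_W$. Condition \eqref{eq:assoc} holds whenever $\phi(f)$ has a closed symmetric extension affiliated with $\M(O)$. In particular, a strongly local field is associated with the net $\A$.

The next lemma is a special case of the positivity condition of \cite{BY90}.

\begin{lemma}\label{lm:holder}
Let $\phi$ be associated with a local net, and let $f,g$ be real test functions supported in spacelike separated double cones $O_1,O_2$. Put $m_{p,q}=\<\Omega,\phi(f)^p\phi(g)^q\Omega\>$. Then for every $N\ge1$
\begin{equation}\label{eq:holder}
 m_{2N+2,2}^{\,3}\le m_{2N,0}\;m_{2N+4,2}\;m_{2N+2,4}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\D_1$ be the span of $\M(O_1)'\D_W$. Define $S_1$ to be zero on $\D_1^\perp$, and on $\D_1$ by
\[
 S_1\sum_iX_i\xi_i=\sum_iX_i\phi(f)\xi_i .
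\]
By \eqref{eq:assoc}, $S_1$ is well defined and symmetric. It is densely defined and commutes with the unitaries of $\M(O_1)'$. So the Cayley transform of its closure is a partial isometry $V\in\M(O_1)$. The unitary
\[
 \begin{pmatrix}V&1-VV^*\\1-V^*V&V^*\end{pmatrix}
\]
is the Cayley transform of a self-adjoint extension of $S_1\oplus(-S_1)$, which is thus affiliated with $\M(O_1)\otimes M_2(\CC)$.

We treat $g$ in the same way, using a second copy of $\CC^2$. This yields two strongly commuting self-adjoint operators on $\hat\cH\otimes\CC^2\otimes\CC^2$. They act as $\phi(f)$ and $\phi(g)$ on the invariant subspace $\D_W\otimes e_1\otimes e_1$. The $m_{p,q}$ are therefore the moments of their joint spectral measure in the vector $\Omega\otimes e_1\otimes e_1$, and \eqref{eq:holder} is H\"older's inequality.
\end{proof}

Positivity on squares does not imply \eqref{eq:holder}. This is the phenomenon behind Motzkin's polynomial, and the proof below follows the method of \cite{Friedrich}. We let $t_1,t_2$ be hermitian variables.

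\begin{lemma}\label{lm:L}
Let $N\ge1$. There is a linear functional $L$ on $\CC[t_1,t_2]$ with $L(P^*P)>0$ for $P\neq0$, which vanishes on $t_1^pt_2^q$ unless $p$ and $q$ are even, and which takes arbitrarily prescribed positive values on $t_1^pt_2^q$ for the four pairs $(p,q)$ in \eqref{eq:holder}.
\end{lemma}
\begin{proof}
The points $\nu_1=(N+1,1)$, $\nu_2=(N,0)$, $\nu_3=(N+2,1)$ and $\nu_4=(N+1,2)$ are pairwise incongruent modulo $2$. The function $\kappa(\nu_1+(x,y))=x^2-xy+y^2$ is strictly convex. It vanishes at $\nu_1$, equals $1$ at $\nu_2,\nu_3,\nu_4$, and is at least $1$ at all other lattice points. Extend the list to an enumeration $(\nu_k)$ of $\NN_0^2$ along which $\kappa$ is nondecreasing.

Put $L(t^{2\nu_k})=\ell_k$, and let $L$ vanish on the other monomials. We need the matrix $(L(t^{\nu_j+\nu_k}))_{j,k}$ to be positive definite. Its leading $4\times4$ block is diagonal, so $\ell_1,\dots,\ell_4>0$ may be prescribed. An entry with $j<k$ is either $0$ or $\ell_i$, where $\nu_i$ is the midpoint of $\nu_j$ and $\nu_k$. In the latter case $\kappa(\nu_i)<\kappa(\nu_k)$, so $i<k$. Hence $\ell_k$ occurs in the leading $k\times k$ block only as the last diagonal entry. We choose it inductively so large that this block is positive definite.
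\end{proof}

\subsection{The truncated functions}

\paragraph{Boundary values.}
Let $\mathcal C\subset\RR^m$ be an open convex cone. A holomorphic function $F$ on $\RR^m+i\mathcal C$ will be called \textbf{tempered} if it is bounded by a polynomial in $|z|$ and $\mathrm{dist}(\im z,\partial\mathcal C)^{-1}$. In this case $F(\cdot+isy)$ converges in $\cS'$ as $s\downarrow0$. The limit does not depend on $y\in\mathcal C$, and its Fourier transform is supported in the dual cone \cite[Section 2-3]{SW}, \cite[Theorem IX.16]{RS}. By Taylor's formula in $s$, its value on $f\in\cS$ is, for large $r$,
\begin{equation}\label{eq:bv}
 \sum_{k=0}^r\frac1{k!}\int F(x+iy)(iy\cdot\partial)^kf(x)\,dx+\int_0^1\frac{s^r}{r!}\int F(x+isy)(iy\cdot\partial)^{r+1}f(x)\,dx\,ds .
\end{equation}
The same argument gives norm convergence for Hilbert space valued $F$. Formula \eqref{eq:bv} also shows that, under uniform bounds, taking boundary values commutes with pointwise limits and with integration over parameters.

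\paragraph{Two families of functions.}
For $z\in\CC^2$ put $z^\pm=z^0\pm z^1$, and let $V_+=\{y\in\RR^2:y^\pm>0\}$. Set
\[
 \T_n=\{z\in(\CC^2)^n:\im(z_{k+1}-z_k)\in V_+\text{ for all }k\},\qquad\T_n^+=\{z\in\T_n:\im z_1\in V_+\}.
\]
For $z=(z_1,\dots,z_m)$ write $z^*=(\bar z_m,\dots,\bar z_1)$. If $z\in\T_m^+$ and $z'\in\T_n^+$, then $(z^*,z')\in\T_{m+n}$.

For $-\im z\in V_+$ let $\Lambda(z)=\log(iz^+)+\log(iz^-)$, with the principal branch. Let
\[
 \Sigma_n(q)=\{\alpha\in[-1,1]^n:\alpha_1+\dots+\alpha_n=q\},
\]
with the permutation invariant measure $d\alpha=d\alpha_1\cdots d\alpha_{n-1}$, which is the counting measure if $n=1$. For $0<\varepsilon\le1$ and $z\in\T_n$ define
\[
 e(\alpha,z)=\exp\Big(\varepsilon\sum_{j<k}\alpha_j\alpha_k\Lambda(z_j-z_k)\Big),\qquad E_n(z)=\int_{\Sigma_n(0)}e(\alpha,z)\,d\alpha .
\]
The integrands are the familiar correlation functions of exponentials of the massless free field \cite{Wightman}. Integrating over $\Sigma_n(0)$ corresponds to giving the zero mode the Lebesgue measure.

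Next, let $L$ be as in Lemma \ref{lm:L}, and give $\CC[t_1,t_2]$ the scalar product $L(P^*P')$. Let $\chi$ be the free scalar field of mass $1$, with vacuum $\Omega_\chi$ and two-point function $\Delta_+$. The field
\[
 \psi(x)=t_1\otimes1+t_2\otimes\chi(x)
\]
has, in the vector $1\otimes\Omega_\chi$, the $n$-point functions
\[
 G_n(z)=\sum_{M}L\big(t_1^{\,n-2|M|}t_2^{\,2|M|}\big)\prod_{\{j<k\}\in M}\Delta_+(z_j-z_k)\qquad(z\in\T_n).
\]
Here $M$ runs over the sets of disjoint pairs in $\{1,\dots,n\}$.

The functions $e(\alpha,\cdot)$ and $G_n$ are tempered on $\T_n$, uniformly in $\alpha$ and $\varepsilon$. We put
\[
 T_n=E_nG_n\qquad(n\ge1)
\]
and use the same symbol for the boundary value. These functions are Poincar\'e invariant, and $T_1=0$.

\begin{lemma}\label{lm:local}
The distribution $T_n$ is symmetric in $x_j,x_{j+1}$ on the set where $x_j-x_{j+1}$ is spacelike.
\end{lemma}
\begin{proof}
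The term of $T_n$ with given $\alpha$ and $M$ is a constant times a product $\prod_{k<l}F_{kl}(z_k-z_l)$. Each factor is $e^{\gamma\Lambda}$ or $e^{\gamma\Lambda}\Delta_+$, with $\gamma$ real. It extends holomorphically across real spacelike points. It is even there, since $\Lambda(x)=\log|x^+x^-|$ when $x^+x^-<0$, and $\chi$ is local.

The product of the factors other than $F_{j,j+1}$ is tempered in a larger convex tube, defined by $\im(z_l-z_k)\in V_+$ for all $k<l$ with $(k,l)\ne(j,j+1)$. This tube contains $\T_n$ and its image under the exchange of $z_j$ and $z_{j+1}$. Hence both give the same boundary value for that product. On the set in question, exchanging $x_j$ and $x_{j+1}$ therefore has the same effect as exchanging the labels $j$ and $j+1$ in $\alpha$ and $M$. This leaves the integral and the sum unchanged.
\end{proof}

\begin{proposition}\label{pr:onebody}
There are a Hilbert space $\cK$ and tempered functions $\Xi:\T_n^+\to\cK$, $n\ge1$, whose values span a dense subspace, such that
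\[
 \<\Xi(z),\Xi(z')\>=T_{m+n}(z^*,z')\qquad(z\in\T_m^+,\ z'\in\T_n^+).
\]
The formula $U_1(g)\Xi(z)=\Xi(gz)$ defines a continuous unitary representation of the proper orthochronous Poincar\'e group satisfying the spectrum condition. The spatial translations $U_1(0,s)$ tend weakly to zero as $s\to\infty$.
\end{proposition}
\begin{proof}
We show that $T_{m+n}(z^*,z')$ is a positive semidefinite kernel on $\bigsqcup_{n\ge1}\T_n^+$. The kernel $G_{m+n}(z^*,z')$ is positive semidefinite, being the Gram kernel of the vectors $\psi(z_1)\cdots\psi(z_n)(1\otimes\Omega_\chi)$. By Schur's product theorem it remains to treat $E_{m+n}$.

Write its integration variable as $(-\alpha_m,\dots,-\alpha_1,\alpha'_1,\dots,\alpha'_n)$. Then $E_{m+n}(z^*,z')$ equals
\begin{equation}\label{eq:E}
 \int dq\int_{\Sigma_m(q)}d\alpha\int_{\Sigma_n(q)}d\alpha'\;\overline{e(\alpha,z)}\,e(\alpha',z')\exp\Big(-\varepsilon\sum_{j,k}\alpha_j\alpha'_k\Lambda(\bar z_j-z'_k)\Big).
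\end{equation}
For $u,u'$ in the upper half plane and $\zeta(u)=(u-i)/(u+i)$, one has
\[
 i(\bar u-u')=\tfrac12\,\overline{(1-iu)}\,(1-iu')\,\big(1-\overline{\zeta(u)}\zeta(u')\big).
\]
Taking logarithms, we find for $z,z'\in\T_1^+$ that $-\Lambda(\bar z-z')=K(z,z')+\overline{r(z)}+r(z')$, where
\[
 K(z,z')=\sum_\pm\sum_{l\ge1}\frac1l\big(\overline{\zeta(z^\pm)}\zeta(z'^\pm)\big)^l,\qquad r(z)=\log2-\sum_\pm\log(1-iz^\pm).
\]
The branches match because both sides are continuous and agree at $z^\pm=z'^\pm=i$. Since $\sum\alpha_j=\sum\alpha'_k=q$, the exponential in \eqref{eq:E} is
\[
 \overline{e^{\varepsilon q\sum_j\alpha_jr(z_j)}}\;e^{\varepsilon q\sum_k\alpha'_kr(z'_k)}\exp\Big(\varepsilon\sum_{j,k}\alpha_j\alpha'_kK(z_j,z'_k)\Big).
\]
The kernel $K$ is positive semidefinite, and exponentials of positive semidefinite kernels are positive semidefinite. Thus for each $q$ the integrand of \eqref{eq:E} is a positive semidefinite kernel in $(\alpha,z)$ and $(\alpha',z')$. Integration preserves this property.

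We obtain $\cK$ and $\Xi$. The function $\Xi$ is polynomially bounded and its scalar products with a total set are holomorphic, so it is tempered. Invariance and continuity of the kernel give the representation $U_1$. For translations $x$, the function $U_1(x)\Xi(z)=\Xi(z_1+x,\dots,z_n+x)$ extends to a tempered function on $\RR^2+iV_+$. This is the spectrum condition.

Finally, translate $z'$ by $(0,s)$ with $s\ge1$. Then $G_{m+n}$ stays bounded, because $|\Delta_+(z)|\le\Delta_+(i\,\im z)$. Each ratio $|\bar z_j^\pm-z_k'^\pm\mp s|/s$ stays between two positive constants. So the integrand of \eqref{eq:E} is bounded by $Cs^{-2\varepsilon q^2}$, and the integral tends to zero by dominated convergence. Hence $\<\Xi(z),U_1(0,s)\Xi(z')\>\to0$, which proves the last claim.
\end{proof}

\subsection{The field and the failure of strong locality}

We now take $\lambda T_n$ as the truncated functions of a field. The passage from conditionally positive functions to an infinitely divisible state is standard; for Wightman fields see \cite{Hegerfeldt}.

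\begin{proposition}\label{pr:field}
For every $\lambda>0$ there is a hermitian scalar field $\Phi_\lambda$, satisfying all Wightman axioms including uniqueness of the vacuum, such that
\begin{equation}\label{eq:partition}
 \<\Omega,\Phi_\lambda(f_1)\cdots\Phi_\lambda(f_n)\Omega\>=\sum_{\mathcal P}\ \prod_{\{j_1<\dots<j_k\}\in\mathcal P}\lambda\,T_k(f_{j_1}\otimes\dots\otimes f_{j_k}).
\end{equation}
The sum runs over all partitions $\mathcal P$ of $\{1,\dots,n\}$.
\end{proposition}
\begin{proof}
Let $\Xi(F)$, $F\in\cS(\RR^{2n})$, be the boundary values of $\Xi$, and let $\cK_0$ be their span. With $F^*(x_1,\dots,x_m)=\overline{F(x_m,\dots,x_1)}$ we have $\<\Xi(F),\Xi(F')\>=T_{m+n}(F^*\otimes F')$. In particular
\[
 \<\Xi(F),\Xi(f\otimes F')\>=\<\Xi(\bar f\otimes F),\Xi(F')\>\qquad(f\in\cS(\RR^2)).
\]
Hence $\rho(f)\Xi(F)=\Xi(f\otimes F)$ is a well defined operator on $\cK_0$, with formal adjoint $\rho(\bar f)$. On the algebraic symmetric Fock space over $\cK_0$, with vacuum $\Omega$ and creation and annihilation operators $b^*,b$, put
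\[
 \Phi_\lambda(f)=\sqrt\lambda\,b^*(\Xi(f))+\sqrt\lambda\,b(\Xi(\bar f))+d\Gamma(\rho(f)).
\]
This field is hermitian. It is covariant under the second quantization $\Gamma(U_1)$, which satisfies the spectrum condition. By Proposition \ref{pr:onebody}, $\Gamma(U_1(0,s))$ tends weakly to the projection onto $\CC\Omega$. So $\Omega$ spans the translation invariant vectors.

Expand the left side of \eqref{eq:partition}. In each term, every particle is created at some position $j_k$, is acted on by $\rho$ at positions $j_{k-1}>\dots>j_2$, and is annihilated at a position $j_1$ to the left of these. It contributes the factor
\[
 \lambda\<\Xi(\bar f_{j_1}),\rho(f_{j_2})\cdots\rho(f_{j_{k-1}})\Xi(f_{j_k})\>=\lambda\,T_k(f_{j_1}\otimes\dots\otimes f_{j_k}).
\]
Each partition without singletons arises exactly once. Since $T_1=0$, this proves \eqref{eq:partition}.

The $n$-point functions are therefore tempered. They are also local. Indeed, if $j$ and $j+1$ lie in the same block, they are adjacent in it and Lemma \ref{lm:local} applies. The remaining partitions are permuted among themselves by the exchange of $j$ and $j+1$. Restricting to the subspace generated from $\Omega$ gives the required field.
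\end{proof}

Give the set of hermitian scalar Wightman fields on $\RR^{1+1}$, taken up to unitary equivalence, the topology of convergence of each $n$-point function on each test function.

\begin{theorem}\label{th:counter}
There are hermitian scalar Wightman fields on $\RR^{1+1}$, with a unique vacuum, which are not associated with any local net. In particular they are not strongly local. The set of such fields contains an open dense set.
\end{theorem}
\begin{proof}
Fix spacelike separated double cones $O_1,O_2$. Let $f=(\Box+1)f_0$, where $f_0\in C_c^\infty(O_1)$ is real and $\int f_0=1$. Then $\int f=1$ and $\chi(f)=0$. Choose a real $g\in C_c^\infty(O_2)$ with $\int g=0$ and $\|\chi(g)\Omega_\chi\|=1$. We have
\[
 \psi(f)=t_1\otimes1,\qquad\psi(g)=t_2\otimes\chi(g).
\]

Fix $N\ge1$ and put $\tau_{p,q}=T_{p+q}(f^{\otimes p}\otimes g^{\otimes q})$. As $\varepsilon\to0$, the function $E_n$ tends pointwise to the measure $c_n>0$ of $\Sigma_n(0)$. By \eqref{eq:bv}, for even $q$,
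\[
 \tau_{p,q}\longrightarrow c_{p+q}\,(q-1)!!\;L(t_1^pt_2^q).
\]
By Lemma \ref{lm:L} we can choose $L$ so that this limit is $2$ for $(p,q)=(2N+2,2)$ and is $1$ for the other three pairs in \eqref{eq:holder}. We then fix $\varepsilon>0$ so small that
\begin{equation}\label{eq:violate}
 \tau_{2N+2,2}^{\,3}>\tau_{2N,0}\;\tau_{2N+4,2}\;\tau_{2N+2,4}.
\end{equation}
The $\tau_{p,q}$ are real, by hermiticity and locality of $T_n$. By \eqref{eq:partition}, the moments of $\Phi_\lambda$ are $m_{p,q}=\lambda\tau_{p,q}+O(\lambda^2)$ for $p+q\ge1$. So \eqref{eq:holder} fails for small $\lambda$, and Lemma \ref{lm:holder} proves the first assertion.

The fields for which \eqref{eq:holder} fails, for these $f,g$ and some $N$, form an open set. To see that it is dense, let $\phi_0$ be any hermitian scalar Wightman field and let $N\ge2$. With $L$ and $\varepsilon$ chosen as above, consider for $s>0$
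\[
 \phi_s=\phi_0\otimes1+s\,(1\otimes\Phi_\lambda),\qquad\lambda=s^{1-2N},
\]
on the subspace generated from the product of the two vacua. This is again a Wightman field with a unique vacuum.

Let $s\to\infty$. By \eqref{eq:partition}, the $n$-point function of $s\Phi_\lambda$ is $s^{n+1-2N}(T_n+o(1))$ for $n\ge1$. Hence for $n\le2N-2$ the $n$-point function of $\phi_s$ tends to that of $\phi_0$. For $n\ge2N$ it equals $s^{n+1-2N}(T_n+o(1))$. The two sides of \eqref{eq:holder} for $\phi_s$, divided by $s^{15}$, therefore tend to the two sides of \eqref{eq:violate}. Thus \eqref{eq:holder} fails for all large $s$. Since $N$ is arbitrary, every neighbourhood of $\phi_0$ contains such a field.
\end{proof}

\subsection{Some remaining questions}

\paragraph{Higher dimensions.}
Uniqueness of the vacuum in Proposition \ref{pr:field} comes from the logarithmic growth of $\Lambda$, which is special to massless fields in two dimensions. We do not know a counterexample with a mass gap, or in three or more spacetime dimensions. By Theorem \ref{th:wightman}, any counterexample must violate (E).

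\paragraph{Faster growth in the energy.}
The operators of Proposition \ref{pr:sharp} are bounded by $e^{H^\alpha}$ for every $\alpha>\frac12$, but they are not smeared Wightman fields. It remains open whether Wightman fields bounded by $e^{H^\alpha}$ with $\frac12\le\alpha<1$ are always strongly local.

\end{document}
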